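# Self-regularization of the nonparametric MLE for mixtures of exponential families in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polyanskiy and Wu conjectured that the nonparametric maximum likelihood estimator (NPMLE) of a Gaussian mixture in $\mathbb R^d$, fitted to a subgaussian sample of size $n$, typically has at most $(\log n)^{C(d)}$ atoms. We prove this in every fixed dimension. For subgaussian mixing distributions we obtain the optimal order $(\log n)^d$, for the ordinary estimator with no constraint on its support. The argument applies to any natural exponential family with a compact parameter set, allows the model to be misspecified, and also gives uniqueness.

## 1. Introduction and results

Let $p_\theta(y)=h(y)e^{\theta\cdot y-\kappa(\theta)}$, $\theta\in\Theta\subset\mathbb R^d$, be a natural exponential family. For a probability measure $\mu$ on $\Theta$ and data $x=(x_1,\dots,x_n)$, put

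$$F_\mu(y)=\int e^{\theta\cdot y-\kappa(\theta)}\,d\mu(\theta),\qquad L(x)=\max_\mu\sum_{i=1}^n\log F_\mu(x_i).$$

An *NPMLE* is a maximizing $\mu$. The *Gaussian NPMLE* is the case $\Theta=\mathbb R^d$, $\kappa(\theta)=|\theta|^2/2$. In all other cases we assume only that $\Theta$ is nonempty and compact and that $\kappa$ is continuous.

Anaya-Izquierdo and Marriott [1] sought to reduce inference over all mixing distributions to a low-dimensional problem. They approximated mixtures by *local mixtures*, which are products of one member of the family with a polynomial, and controlled the error when the mixing is small. We show that maximum likelihood makes such a reduction exactly, without small mixing: the maximizer over all mixing distributions is a finite mixture with very few components.

### Previous results

- Lindsay [6] showed that some NPMLE has at most $n$ atoms.
- For $d=1$, Polyanskiy and Wu [9] showed that the Gaussian NPMLE of subgaussian data has $O(\log n)$ atoms, and they treated certain other one-dimensional exponential families. For $d\ge2$ they conjectured that the Gaussian NPMLE is unique and, for a subgaussian sample, typically $(\log n)^{C(d)}$-atomic.
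- Their proof gives a deterministic bound in terms of the range of the data. Polyanskiy and Sellke [8] showed that no such bound exists for $d\ge2$. Uniqueness can also fail [10].
- Wang [12] proved almost sure uniqueness of the Gaussian NPMLE, which therefore has at most $n$ atoms. To our knowledge, this was the best bound for this estimator when $d\ge2$.
- Han, Shen and Wu [4] proved the bound $O_{\mathbb P}((\log n/\log\log n)^d)$ for Gaussian mixtures when the estimator is constrained to a *fixed cube* that supports the true mixing distribution. They obtained $O_{\mathbb P}(1)$ when the latter is finitely supported.
- Jiang [5] proved a polylogarithmic bound for a *randomly reweighted* likelihood, also over a fixed compact set.

### New results

Fix $d\ge1$ and $\tau>0$. "With high probability" means with probability at least $1-n^{-\tau}$ for all large $n$. Constants do not depend on $n$.

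**Theorem 1 (the Polyanskiy–Wu conjecture, with the sharp exponent).**

(a) Let $X_i\sim N(\xi_i,I_d)$ be independent, with $\max_i|\xi_i|\le A\sqrt{\log n}$. With high probability, the Gaussian NPMLE is unique and has at most $C(\log n)^d$ atoms, where $C=C(d,A,\tau)$.

(b) The same holds for an i.i.d. sample from $\mu_0*N(0,I_d)$ with $\mu_0$ subgaussian.

(c) If $\mu_0=N(0,\sigma^2I_d)$ with $\sigma>0$, then with probability tending to one the Gaussian NPMLE has at least $c(\log n)^d$ atoms, for some $c>0$.

For a density $p$, write $\omega_p(s)=\sup_{|u|_\infty\le s}\|p(\cdot+u)-p\|_1$. Call $p$ *$L^1$-Hölder* if $\omega_p(s)=O(s^\beta)$ for some $\beta>0$. Every density of bounded variation has this property. In the next theorem, $p$ need not be a mixture of the fitted family.

**Theorem 2 (general families and misspecification).** Let $\Theta$ be compact, and let the $X_i$ be i.i.d. with an $L^1$-Hölder density $p$.

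(a) Suppose $\mathbb E\,e^{|X_1|^a}<\infty$ for some $a>0$. With high probability, the NPMLE is unique and has at most $(\log n)^{C(d,a)}$ atoms. The same holds for the Gaussian NPMLE over $\mathbb R^d$.

(b) Suppose $A^{-1}e^{-AU}\le p\le Ae^{-U}$, where $A\ge1$ and $U:\mathbb R^d\to[0,\infty]$ is convex with $\int e^{-U}<\infty$. With high probability, the NPMLE is unique and has at most $C(\log n)^d$ atoms. If $\liminf_{|y|\to\infty}U(y)/|y|^a>0$ for some $a>1$, the bound improves to $C(\log n/\log\log n)^d$.

(c) Suppose the $p_\theta$ are log-concave Lebesgue densities and $p=\int p_\theta\,d\mu_0(\theta)$, with $\mu_0$ compactly supported in the interior of the natural parameter space. Then $p$ is $L^1$-Hölder and satisfies the first hypothesis of (b).

Part (b) contains the $(\log n/\log\log n)^d$ bound of [4]. It extends that bound to arbitrary compact sets, other families and misspecified models, with polynomially small failure probability.

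The method also applies to curved families. One example is the heteroscedastic model of [10] with random scalar precisions.

**Theorem 3.** Let $w_1,\dots,w_n$ be i.i.d. and observed, with an $L^1$-Hölder density supported in $[w_-,w_+]\subset(0,\infty)$. Given these, let $X_i\sim N(\xi_i,I_d/w_i)$ be independent, with deterministic $|\xi_i|\le A\sqrt{\log n}$. With high probability,
$$\sum_i\log\int e^{-w_i|X_i-\theta|^2/2}\,d\mu(\theta)$$
has a unique maximizer among probability measures on $\mathbb R^d$, and it has at most $C(\log n)^d$ atoms.

All these results require data with densities. We do not claim that the exponent in Theorem 2(a) is optimal, and we do not recover the $O_{\mathbb P}(1)$ result of [4].

### Method

The proofs in [4, 9] count critical points of the dual certificate. We instead move the data in directions that local mixtures of degree less than $m$ cannot detect to first order. In those directions, refitting the mixture gains almost no likelihood, so the curvature of $L$ due to refitting is tiny on average. If the NPMLE has too many atoms, however, moving mass among them forces much larger curvature in one of these directions. By convexity, this can happen only on a small set of data.

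Two ingredients have precedents. Wang [12] used convexity of $L$ in the data, and the fact that differentiation multiplies the masses by $\theta$, to prove uniqueness. Jiang [5] used the curvature created by moving mass among atoms, with respect to artificial likelihood weights.

## 2. A deterministic theorem

Let $Q=[-1,1]^d$, and let $\mathcal P_j$ be the real polynomials of degree at most $j$ in $d$ variables. We use $|\cdot|$ for Euclidean norm, Lebesgue measure and the order of a multi-index.

For a power series $f=\sum f_\alpha y^\alpha$, let $f_{<j}$ and $f_{\ge j}$ be its parts of degree $<j$ and $\ge j$. Put $\|f\|=\sum_\alpha3^{|\alpha|}|f_\alpha|$. Since $\binom\alpha\gamma2^{|\alpha-\gamma|}\le3^{|\alpha|}$,

$$|\partial^\gamma f(y)|\le\gamma!\,\|f\|\qquad(y\in2Q).\tag{1}$$

Fix an integer $m\ge1$ and a number $M$.

- A data set $x\in Q^n$ is **norming** if $\|P\|\le M\max_i|P(x_i)|$ for all $P\in\mathcal P_{3m}$.
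- A data set is **$m$-regular** if its NPMLE is unique and finitely supported, and every function on the support is the restriction of a polynomial in $\mathcal P_{m-1}$.

For $m$-regular data, the NPMLE has at most $\dim\mathcal P_{m-1}\le m^d$ atoms.

**Theorem 4.** There is an absolute constant $C_0$ with the following property. Suppose
$$\Theta\subset[-T,T]^d,\qquad 0<T\le m,\qquad M\ge\max(n,e^{dm}),$$
and put $s=(T/m)^{m/2}$. In every closed axis-parallel cube $D\subset\mathbb R^{nd}$ of side $s$, the data sets that are norming but not $m$-regular lie in a Borel subset of measure at most $M^{C_0}s\,|D|$.

**Proof.** Write $a\preceq b$ if $a\le M^Cb$ for an absolute constant $C$. These constants never depend on $C_0$, which is chosen last. Note that $n,d,m\preceq1$. We may assume $s\le M^{-C_0}$, since otherwise there is nothing to prove.

Say that an entire function $f$ has *type $t$* if $|\partial^\alpha f(0)|\le t^{|\alpha|}$ for all $\alpha$. If $t\le m$, this implies

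$$\|f_{\ge j}\|\le(t/m)^j\sum_\alpha\frac{(3m)^{|\alpha|}}{\alpha!}\le M^3(t/m)^j.\tag{2}$$

For every $\mu$, the function $F_\mu/F_\mu(0)$ is the Laplace transform of a probability measure on $\Theta$. It therefore has type $T$, and it lies between $M^{-2}$ and $M^2$ on $2Q$.

If $\mu$ is an NPMLE for data $z$, differentiating the likelihood towards any other mixing distribution $\nu$ gives

$$\sum_iF_\nu(z_i)/F_\mu(z_i)\le n.\tag{3}$$

We may assume that $D$ contains a norming data set $x$, which we fix. Then $D\subset(2Q)^n$. Fix an NPMLE $\mu_x$ for $x$ and put $F=F_{\mu_x}$. After adding a constant to $\kappa$, we have $F(0)=1$. Let
$$\mathcal G=\{F_\mu:\mu\text{ is an NPMLE for some }z\in D\}.$$

**Step 1. The fit is stable on $D$.** Let $G\in\mathcal G$ correspond to $z\in D$. By (3), $G(x_i)\le F(x_i)$ for some $i$, and $F(z_j)\le G(z_j)$ for some $j$. Hence $M^{-4}\le G(0)\le M^4$. With (2), this gives

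$$\|G\|\preceq1,\qquad\sup_{2Q}1/G\preceq1,\qquad\|G_{\ge m}\|\preceq s^2.\tag{4}$$

These bounds apply to $F$ as well. We will repeatedly use the following consequence of (1) and (4): on $2Q$, the functions $f/F$ and $f/G$, and their derivatives of order at most two, are $\preceq\|f\|$ in absolute value.

Put $\Delta=G-F$. Applying (3) at both $x$ and $z$,

$$\sum_i\frac{\Delta^2}{FG}(x_i)=\sum_i\Big(\frac GF+\frac FG-2\Big)(x_i)\le\sum_i\Big[\frac FG(x_i)-\frac FG(z_i)\Big]\preceq s\|\Delta\|.$$

The last step uses $F/G=1-\Delta/G$ and $|z_i-x_i|_\infty\le s$. Now apply the norming property to $\Delta_{<m}$ and use (4):
$$\|\Delta\|\preceq\max_i|\Delta(x_i)|+s^2\preceq\sqrt{s\|\Delta\|}+s^2.$$
It follows that

$$\|G-F\|\preceq s\qquad(G\in\mathcal G).\tag{5}$$

**Step 2. Directions that low-degree polynomials cannot detect.** Define the linear map
$$\Phi f=\big(\nabla(f/F)(x_i)\big)_{i\le n}\in\mathbb R^{nd}.$$
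Then $\Phi F=0$ and $|\Phi f|\preceq\|f\|$. We first prove a converse for polynomials:

$$\|P\|\preceq|\Phi P|\qquad\text{if }P\in\mathcal P_{2m}\text{ and }P(0)=0.\tag{6}$$

Let $W=F\nabla P-P\nabla F=F^2\nabla(P/F)$, and let $\widetilde W=F_{<m}\nabla P-P\nabla F_{<m}$. The components of $\widetilde W$ lie in $\mathcal P_{3m}$, and $|W-\widetilde W|\preceq s^2\|P\|$ on $Q$. The norming property therefore gives
$$\sup_Q|W|\preceq|\Phi P|+s^2\|P\|.$$
Integrating $\nabla(P/F)$ along segments from $0$ gives $\sup_Q|P|\preceq\sup_Q|W|$. Using the norming property again, $\|P\|\preceq|\Phi P|+s^2\|P\|$. For $C_0$ large the last term can be absorbed on the left, which proves (6).

Let $E\subset\mathbb R^{nd}$ be the orthogonal complement of
$$\{\Phi P:P\in\mathcal P_{m-1},\ P(0)=0\},$$
and let $\Pi$ be the orthogonal projection onto $E$. For $G\in\mathcal G$, the function $f=G-G(0)F$ vanishes at $0$, so $\Pi\Phi G=\Pi\Phi f=\Pi\Phi f_{\ge m}$. By (4),

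$$|\Pi\Phi G|\preceq s^2\qquad(G\in\mathcal G).\tag{7}$$

We next identify functions with a much larger projection. For $0<\eta<1$ put $\Lambda=m\eta^{1/m}$. Call $g$ a **witness** if it has type $\Lambda$ and $|\partial^\alpha g(0)|=\Lambda^m$ for some $\alpha$ with $|\alpha|=m$.

Let $g$ be a witness and put $f=g-g(0)F$. Then $f(0)=0$. Since $|g(0)|\le1$, (2) and (4) give $\|f_{\ge2m}\|\preceq\eta^2+s^2$. By the definition of $\Pi$, there is $P_0\in\mathcal P_{m-1}$ with $P_0(0)=0$ such that $\Pi\Phi g=\Phi(f-P_0)$. Put $P=f_{<2m}-P_0$. Then
$$|P_\alpha|=|f_\alpha|\ge\Lambda^m/\alpha!-\|F_{\ge m}\|\ge\eta-\|F_{\ge m}\|,\qquad\Phi P=\Pi\Phi g-\Phi f_{\ge2m}.$$
By (6), there is an absolute constant $C_1\ge4$, independent of $\eta$, such that
$$\eta\le M^{C_1}\big(|\Pi\Phi g|+\eta^2+s^2\big).$$
From now on fix $\eta=M^{-C_1}/4$, so that $1/\eta\preceq1$. For $C_0$ large we have $s\le\eta$, and hence

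$$|\Pi\Phi g|\ge2\eta^2\qquad\text{for every witness }g.\tag{8}$$

Also $T<\Lambda$, because $(T/m)^m=s^2<\eta$.

**Step 3. Irregular data produce a witness.** For a mixing distribution $\mu$, let
$$V_\mu=\Big\{g_b(y)=\int e^{\theta\cdot y-\kappa(\theta)}b(\theta)\,d\mu(\theta):\ b\in L^\infty(\mu)\Big\}.$$
This space is closed under differentiation. The derivatives of $g_b$ at $0$ are the moments of the compactly supported signed measure $e^{-\kappa}b\mu$, so $b\mapsto g_b$ is injective.

*Claim: if $z$ is norming and $V_\mu$ contains no witness for any NPMLE $\mu$ of $z$, then $z$ is $m$-regular.*

Let $\mu$ be an NPMLE for $z$, and let $0\ne g\in V_\mu$. Since $T<\Lambda$, the numbers $|\partial^\gamma g(0)|\Lambda^{-|\gamma|}$ tend to zero as $|\gamma|\to\infty$. They therefore attain a positive maximum at some $\gamma$. Rescale $g$ so that this maximum is $1$.

If $|\gamma|\ge m$, write $\gamma=\alpha+\gamma'$ with $|\alpha|=m$. Then $\Lambda^{-|\gamma'|}\partial^{\gamma'}g\in V_\mu$ is a witness, contrary to assumption. So $|\gamma|<m$, and

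$$\|g_{<m}\|\ge\Lambda^{|\gamma|}/\gamma!\ge(\Lambda/m)^{|\gamma|}\ge\eta.\tag{9}$$

In particular, the map $b\mapsto\big(\int\theta^\alpha e^{-\kappa}b\,d\mu\big)_{|\alpha|<m}$ is injective on $L^\infty(\mu)$. Thus $L^\infty(\mu)$ is finite-dimensional, so $\mu$ has finite support $\{\theta_1,\dots,\theta_k\}$. Injectivity also says that the matrix $(\theta_j^\alpha)_{j\le k,\,|\alpha|<m}$ has rank $k$. This is the required interpolation property.

Suppose $\mu_1\ne\mu_2$ are both NPMLEs. Their average $\mu$ is an NPMLE, and $g=F_{\mu_1}-F_{\mu_2}$ is a nonzero element of $V_\mu$. By strict concavity of the logarithm, $g(z_i)=0$ for all $i$. Rescale $g$ as above. The norming property of $z$ and (2) give
$$\|g_{<2m}\|\le M\max_i|g_{\ge2m}(z_i)|\le M^4\eta^2<\eta.$$
This contradicts (9), and the claim follows.

**Step 4. Curvature along $E$ is small on average.** Define
$$\Gamma(z)=L(z)-\sum_i\log F(z_i),\qquad\Gamma_G(z)=\sum_i\log\frac GF(z_i).$$
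The function $L$ is finite and convex, so $\Gamma$ is continuous. On $D$ we have $\Gamma=\max_{G\in\mathcal G}\Gamma_G$.

Fix $G\in\mathcal G$ and put $u=G/F-1$. By (5), $u$ and its first two derivatives are $\preceq s$ on $2Q$. Since $\nabla\log(G/F)=(F/G)\nabla u$, the Hessian of $\log(G/F)$ is $\preceq s$ there. For $z\in D$ we also get
$$|\nabla\log(G/F)(z_i)-\nabla u(x_i)|\preceq s^2.$$
Now $(\nabla u(x_i))_i=\Phi G$. By (7), there is $K\preceq1$ such that, for all unit vectors $v\in E$ and all $G\in\mathcal G$,

$$|\partial_v\Gamma_G|\le Ks^2,\qquad|\partial_v^2\Gamma_G|\le Ks\qquad\text{on }D.\tag{10}$$

Consider a chord $\{z^0+tv:0\le t\le t_0\}$ of $D$. Its length satisfies $t_0\le\sqrt{nd}\,s$. By (10), the function
$$\psi(t)=\Gamma(z^0+tv)+Kst^2/2$$
is a supremum of convex functions with Lipschitz constants $\preceq s^2$. Hence $\psi$ is convex with Lipschitz constant $\preceq s^2$. Its second derivative exists almost everywhere, is nonnegative, and satisfies $\int_0^{t_0}\psi''\preceq s^2$.

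For $\lambda>0$, let $B_v(\lambda)$ be the Borel set of interior points $z$ of $D$ at which
$$\liminf_{t\to0}\frac{\Gamma(z+tv)+\Gamma(z-tv)-2\Gamma(z)}{t^2}\ge\lambda-Ks.$$
By Markov's inequality, it meets each chord parallel to $v$ in a set of length $\preceq s^2/\lambda$. The projection of $D$ onto $v^\perp$ has measure at most $\sqrt{nd}\,|D|/s$. Fubini's theorem gives

$$|B_v(\lambda)|\preceq s|D|/\lambda.\tag{11}$$

**Step 5. A witness forces large curvature.** Fix an orthonormal basis of $E$. Let $z$ be an interior point of $D$ that is norming but not $m$-regular. By Step 3, it has an NPMLE $\mu$ with a witness $g=g_b\in V_\mu$. By (8), some basis vector $v=(v_1,\dots,v_n)$ satisfies $|v\cdot\Phi g|\ge2\eta^2/\sqrt{nd}$.

Put $G=F_\mu$, $\bar b=\int b\,d\mu$ and $\zeta=g/G-\bar b$. For all small $\varepsilon$ of either sign, $\mu_\varepsilon=(1+\varepsilon(b-\bar b))\mu$ is a probability measure, and $F_{\mu_\varepsilon}=G(1+\varepsilon\zeta)$. Optimality of $\mu$ gives $\sum_i\zeta(z_i)=0$. Since $\|g\|\le M^3$ by (2),
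$$\sum_i\zeta(z_i)^2\le\sum_i(g/G)(z_i)^2\le H,$$
where $H=M^{C_2}$ and $C_2$ is absolute.

Let $a=\sum_iv_i\cdot\nabla\zeta(z_i)$. By (5) and $|z_i-x_i|_\infty\le s$, we have $|a-v\cdot\Phi g|\preceq s$. For $C_0$ large, it follows that $|a|\ge\eta^2/\sqrt{nd}$.

Use $\mu_\varepsilon$ with $\varepsilon=at/H$ as a competitor for the data $z+tv$. For small $|t|$ this gives
$$\Gamma(z+tv)\ge\Gamma_G(z+tv)+\sum_i\log\Big(1+\frac{at}H\,\zeta(z_i+tv_i)\Big),$$
with equality at $t=0$. The right side is smooth. By (10), its second derivative at $0$ is at least
$$-Ks+\frac{2a^2}H-\frac{a^2}{H^2}\sum_i\zeta(z_i)^2\ge-Ks+\frac{a^2}H.$$
Thus $z\in B_v(\lambda)$ with $\lambda=\eta^4/(ndH)$, and $1/\lambda\preceq1$.

The boundary of $D$ is a null set. Summing (11) over the at most $nd$ basis vectors, and taking $C_0$ large enough, proves the theorem. ∎

## 3. A finite-sample bound for random data

**Theorem 5.** There is $C_d$, depending only on $d$, with the following property. Let $\Theta\subset[-T,T]^d$, $0<T\le m$ and $s=(T/m)^{m/2}$. Let $Y_1,\dots,Y_n$ be independent with densities $p_1,\dots,p_n$. Suppose that for some $q,\delta>0$,
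$$|\{y\in Q:p_i(y)\ge q\}|\ge\delta|Q|\qquad\text{for all }i.$$
Then $(Y_1,\dots,Y_n)$ is $m$-regular outside an event of probability at most

$$\sum_i\mathbb P(Y_i\notin Q)+(2/\delta)^{C_dm^{d+1}}e^{-nq\delta}+n^{C_d}(2/\delta)^{C_dm}s+2^d\sum_i\omega_{p_i}(s).\tag{12}$$

**Proof.** We first show that the data are norming. We use the multivariate Remez inequality of Brudnyi and Ganzburg [2]: for $P\in\mathcal P_j$ and measurable $S\subset Q$ of positive measure,
$$\sup_Q|P|\le(4d|Q|/|S|)^j\sup_S|P|.$$
Take $j=3m$ and $\varepsilon=(\delta/8d)^j$. If $\sup_Q|P|=1$, then $|\{y\in Q:|P(y)|\le\varepsilon\}|\le\delta|Q|/2$. Hence
$$\mathbb P(Y_i\in Q,\ |P(Y_i)|>\varepsilon)\ge q\delta|Q|/2\ge q\delta.$$
The unit sphere of $\mathcal P_j$ in the supremum norm has an $\varepsilon/2$-net of size at most $(5/\varepsilon)^{(j+1)^d}$. Take a union bound over this net. Outside an event covered by the first two terms of (12), all $Y_i$ lie in $Q$ and
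$$\sup_Q|P|\le(2/\varepsilon)\max_i|P(Y_i)|\qquad\text{for all }P\in\mathcal P_j.$$

To pass to $\|P\|$, expand $P$ in products of Chebyshev polynomials. There are at most $(d+1)^j$ terms, with coefficients bounded by $2^j\sup_Q|P|$. By the three-term recurrence, each product has norm $\|\cdot\|$ at most $7^j$. So $\|P\|\le(14(d+1))^j\sup_Q|P|$. The data are therefore norming with $M=n(2/\delta)^{C'm}$, for a suitable $C'=C'(d)\ge2d$.

Now tile $\mathbb R^{nd}$ by the cubes of the grid $s\mathbb Z^{nd}$. Let $B$ be the union of the Borel sets that Theorem 4 provides in these cubes. Let $\bar p_i$ be obtained by averaging $p_i$ over each cell of $s\mathbb Z^d$. The product density $\prod_i\bar p_i$ is constant on each cube, so it gives $B$ probability at most $M^{C_0}s$. Finally,
$$|p_i(y)-\bar p_i(y)|\le s^{-d}\int_{[-s,s]^d}|p_i(y+u)-p_i(y)|\,du,$$
so $\|p_i-\bar p_i\|_1\le2^d\omega_{p_i}(s)$. The $L^1$ distance between the two product densities is at most the sum of these quantities. This gives the last two terms of (12). ∎

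## 4. Proofs of the upper bounds

An invertible affine change of data $X=y_1+SY$ leaves the problem unchanged, provided $\theta$ is replaced by $S^\top\theta$ and $\theta\cdot y_1$ is absorbed into $\kappa$.

We also use a standard observation. If all the data lie in $[-R,R]^d$, then the Gaussian NPMLEs are exactly the NPMLEs over $\Theta=[-R,R]^d$. Indeed, projecting an outside point onto this cube strictly decreases its distance to every observation.

In each proof below, the bound (12) and the probability of any other excluded event are $o(n^{-\tau})$.

**Proof of Theorem 1(a,b).** Put $A'=A+\sqrt{2\tau+4}$, $R=A'\sqrt{\log n}$ and $Y_i=X_i/R$. Then $\sum_i\mathbb P(Y_i\notin Q)\le2dn^{-\tau-1}$. By the observation above, we may apply Theorem 5 with $T=R^2$.

The density of $Y_i$ is
$$p_i(y)=R^d(2\pi)^{-d/2}e^{-|Ry-\xi_i|^2/2}.$$
For large $n$, it is at least $q=n^{-1/2}$ on the ball of radius $1/A'$ about $\xi_i/R$. This ball lies in $Q$, so $\delta$ can be taken to be a positive constant. Also $\omega_{p_i}(s)\le\sqrt d\,Rs$.

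Take $m=\lceil KT\rceil$ for a large constant $K$. Then $s\le K^{-m/2}$, so $(2/\delta)^{C_dm}s\le e^{-m}\le n^{-K}$. This controls the last two terms of (12). The second term is at most $\exp(O(\log^{d+1}n)-\delta\sqrt n)$. The data are thus $m$-regular with high probability, which proves (a).

For (b), the latent means satisfy $\max_i|\xi_i|\le A\sqrt{\log n}$ with probability $1-o(n^{-\tau})$ if $A$ is large. Condition on them and apply (a). ∎

**Proof of Theorem 2(a).** Put $R=((\tau+2)\log n)^{1/a}$ and $Y_i=X_i/R$. By Markov's inequality, the first term of (12) is $O(n^{-\tau-1})$. For large $n$ we may take $T=R^2$, both for compact $\Theta$ and for the Gaussian NPMLE.

The density $p$ is bounded below by a positive constant on some bounded set of positive measure. We may therefore take $q$ constant and $\delta=cR^{-d}$. The $L^1$ modulus of the density of $Y_i$ is $\omega_p(Rs)$.

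Choose $m=\lceil(2/\delta)^{2C_d}T\log^2n\rceil$. Then $(2/\delta)^{C_dm}s\le(\log n)^{-m}$, which is smaller than every negative power of $n$. For large $n$ we also have $m^d\le(\log n)^{C(d,a)}$. So (12) is $o(n^{-\tau})$. ∎

**Proof of Theorem 2(b).** A log-concave function with finite positive integral decays at least exponentially. Hence $U(y)\ge c|y|^a-C$, with $a=1$ in general and with the given $a>1$ in the second case.

Let $t=(2\tau+4)\log n$ and $\Omega_n=\{U\le t\}$. This convex set has diameter $O((\log n)^{1/a})$ and, for large $n$, volume bounded below. Moreover,
$$\mathbb P(X_1\notin\Omega_n)\le Ae^{-t/2}\int e^{-U/2}=O(n^{-\tau-2}).$$

Fix $y_0$ with $U(y_0)<\infty$, and put $\rho=1/(4A(2\tau+4))$. For large $n$, the set $(1-\rho)y_0+\rho\Omega_n$ lies in $\Omega_n$. On this set, convexity gives $U\le U(y_0)+(\log n)/(4A)$, so $p\ge cn^{-1/4}$.

By John's ellipsoid theorem, there is an affine change $X=y_1+SY$ under which the closure of $\Omega_n$ lies between the centered balls of radii $1/d$ and $1$. Then $\|S\|_{\rm op}=O((\log n)^{1/a})$, and $|\det S|$ is bounded below. Theorem 5 therefore applies with
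$$q=n^{-1/2},\qquad\delta\text{ constant},\qquad T=C(\log n)^{1/a},\qquad\omega_{p_i}(s)=O((s\log n)^\beta).$$

If $a=1$, take $m=\lceil K\log n\rceil$ with $K$ large, and conclude as in Theorem 1. If $a>1$, take $m=\lceil K\log n/\log\log n\rceil$. Then
$$s=n^{-(1-1/a)K/2+o(1)},\qquad(2/\delta)^{C_dm}=n^{o(1)},$$
and again a large constant $K$ suffices. ∎

**Proof of Theorem 2(c).** Fix $\theta_0\in\operatorname{supp}\mu_0$. For $\theta\in\operatorname{supp}\mu_0$, put
$$\theta_+=\theta+\varepsilon(\theta-\theta_0),\qquad\theta_-=\theta_0-\varepsilon(\theta-\theta_0).$$
For small $\varepsilon>0$, all these points lie in one compact polytope in the interior of the natural parameter space. On this polytope $\kappa$ is bounded. Each density indexed by it is therefore at most a constant times the maximum of the densities at the vertices. These are log-concave, so we have a uniform bound $p_\theta(y)\le Ce^{-c|y|}$ on the polytope.

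Each $p_\theta$ is unimodal on lines, so for $u\ne0$,
$$\|p_\theta(\cdot+u)-p_\theta\|_1\le2|u|\int_{u^\perp}\sup_t p_\theta(y+tu)\,dy\le C|u|.$$
Integrating over $\mu_0$ shows that $p$ is $L^1$-Hölder.

Let $\rho=\varepsilon/(1+\varepsilon)$. Then $\theta=(1-\rho)\theta_++\rho\theta_0$ and $\theta_0=(1-\rho)\theta_-+\rho\theta$. Since $p_{\theta_\pm}$ and $\kappa$ are bounded,
$$p_\theta\le Cp_{\theta_0}^{\rho},\qquad p_{\theta_0}\le Cp_\theta^{\rho}.$$
The hypothesis of (b) thus holds with $U=\rho\log(\sup p_{\theta_0}/p_{\theta_0})$ and $A$ large. ∎

**Proof of Theorem 3.** Let $R=A'\sqrt{\log n}$ with $A'$ large. Outside an event of probability $o(n^{-\tau})$, all $X_i$ lie in $[-R,R]^d$, and the projection argument restricts $\theta$ to this cube. Put
$$Y_i=\Big(\frac{w_iX_i}{w_+R},\ \frac{w_i}{w_+}\Big),\qquad\vartheta(\theta)=\Big(w_+R\,\theta,\ -\frac{w_+|\theta|^2}2\Big).$$
Up to a factor not involving $\theta$, the kernel is $e^{\vartheta(\theta)\cdot Y_i}$. This is our problem in dimension $d+1$, with $\kappa=0$ and $T=O(\log n)$.

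Let $r$ be the density of $w_i$, and choose $q_0>0$ with $|\{r\ge q_0\}|>0$. For large $n$, the density $p_i$ of $Y_i$ is at least $n^{-1/2}$ wherever $r(w_i)\ge q_0$ and $w_+|X_i-\xi_i|^2\le\log n$. This region occupies a fraction of $[-1,1]^{d+1}$ that is bounded below.

The conditional law of $w_iX_i$ is $N(w_i\xi_i,w_iI_d)$. In total variation, this law is $O(1)$-Lipschitz under translations and $O(R)$-Lipschitz in $w_i\in[w_-/2,2w_+]$. Hence $\omega_{p_i}(s)\le\omega_r(w_+s)+CRs$ for small $s$.

As in Theorem 1, the data are $m$-regular with high probability, with $m=O(\log n)$. A polynomial of degree less than $m$ in $\vartheta(\theta)$ has degree less than $2m$ in $\theta$. The interpolation property therefore bounds the number of atoms by $(2m)^d$. ∎

## 5. Proof of the lower bound, Theorem 1(c)

We combine a standard inequality for convex models (see van de Geer [11]) with the trigonometric moment method of Ma, Wu and Yang [7]. Let $p$ be the true density, $\hat\mu$ an NPMLE, and $\hat p$ the density of $\hat\mu*N(0,I_d)$. Write $\mathbb E_n$ for the empirical average.

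*The fitted density is accurate.* Put $\psi=2\hat p/(\hat p+p)\in[0,2]$. By (3), $\mathbb E_n(p/\hat p)\le1$, so Jensen's inequality gives $\mathbb E_n\psi\ge1$. By Cauchy–Schwarz,
$$\int\psi p=1-\frac12\int\frac{(\hat p-p)^2}{\hat p+p}\le1-\frac14\|\hat p-p\|_1^2.$$
Therefore $\|\hat p-p\|_1^2\le4(\mathbb E_n\psi-\int\psi p)$.

Choose $R=C\sqrt{\log n}$ so that $p$ has mass at most $n^{-2}$ outside $[-R,R]^d$. With probability tending to one, this cube contains the data and hence the support of $\hat\mu$. The gradients of $\log\hat p$ and $\log p$ are then $O(R)$ on the cube, so $\psi$ is $O(R)$-Lipschitz there.

Divide the cube into $N^d$ equal cells, where $N=\lceil n^{1/(d+2)}\rceil$. Let $Z$ be the sum over the cells of the absolute differences between empirical and true probabilities. Then $\mathbb EZ\le\sqrt{N^d/n}$, and
$$\mathbb E_n\psi-\int\psi p\le CR^2/N+2Z.$$
So $\|\hat p-p\|_1\le n^{-c_1}$ with probability tending to one, where $c_1=1/(2d+5)$.

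*Accuracy requires many atoms.* For an integer $J\ge1$, consider the Hermitian matrix
$$H_\mu=\Big(\int e^{\mathrm i(j-l)\cdot\theta/\sqrt J}\,d\mu(\theta)\Big)_{j,l\in\{1,\dots,J\}^d}.$$
Its rank is at most the size of the support of $\mu$.

The functions $e^{\mathrm ij\cdot\theta/\sqrt J}$ are orthogonal on $[-\pi\sqrt J,\pi\sqrt J]^d$, and the density of $\mu_0$ is at least $e^{-CJ}$ there. Hence the least eigenvalue of $H_{\mu_0}$ is at least $e^{-CJ}$.

At frequency $t$, the characteristic functions of $\hat\mu$ and $\mu_0$ differ by at most $e^{|t|^2/2}\|\hat p-p\|_1$. The frequencies in $H_\mu$ satisfy $|t|^2\le dJ$, so
$$\|H_{\hat\mu}-H_{\mu_0}\|_{\rm op}\le J^de^{dJ/2}n^{-c_1}.$$
Take $J=\lfloor c_2\log n\rfloor$ with $c_2>0$ small. For large $n$ the right side is less than $e^{-CJ}$, so $H_{\hat\mu}$ is nonsingular. Thus $\hat\mu$ has at least $J^d\ge c(\log n)^d$ atoms. ∎

## References

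The standard facts used about log-concave functions and John's ellipsoid can be found in [3].

1. K. Anaya-Izquierdo and P. Marriott. Local mixture models of exponential families. *Bernoulli* 13 (2007). arXiv:0709.0447.
2. Yu. A. Brudnyi and M. I. Ganzburg. On an extremal problem for polynomials in $n$ variables. *Math. USSR Izvestija* 7 (1973), 345–356.
3. S. Brazitikos, A. Giannopoulos, P. Valettas and B.-H. Vritsiou. *Geometry of Isotropic Convex Bodies*. American Mathematical Society, 2014.
4. Y. Han, Y. Shen and Y. Wu. Self-regularization and structural adaptation of NPMLE for Gaussian mixture models in all dimensions. arXiv:2610.40566 (2026).
5. H. Jiang. Polylogarithmic sparsity of randomly reweighted NPMLEs for Gaussian mixtures. arXiv:2610.01088 (2026).
6. B. G. Lindsay. The geometry of mixture likelihoods: a general theory. *Ann. Statist.* 11 (1983), 86–94.
7. Y. Ma, Y. Wu and P. Yang. On the best approximation by finite Gaussian mixtures. *IEEE Trans. Inform. Theory* (2025).
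8. Y. Polyanskiy and M. Sellke. Nonparametric MLE for Gaussian location mixtures: certified computation and generic behavior. arXiv:2503.20193 (2025).
9. Y. Polyanskiy and Y. Wu. Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244 (2020).
10. J. A. Soloff, A. Guntuboyina and B. Sen. Multivariate, heteroscedastic empirical Bayes via nonparametric maximum likelihood. arXiv:2109.03466 (2021).
11. S. van de Geer. *Empirical Processes in M-Estimation*. Cambridge University Press, 2000.
12. H. Wang. Almost-sure uniqueness of the Gaussian location NPMLE. arXiv:2609.23903 (2026).
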